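\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\newcommand{\EProof}{\hfill$\blacksquare$}
\newcommand{\hd}[1]{\medskip\noindent\textbf{#1}\ }
\def\E{\mathbb E}\def\Z{\mathbb Z}\def\Tr{\mathrm{Tr}}\def\HS{\mathrm{HS}}
\def\cH{\mathcal H}\def\cS{\mathcal S}\def\cG{\mathcal G}\def\cD{\mathcal D}
\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cF{\mathcal F}\def\g{\mathfrak g}

\begin{document}
\title{\bf\small THE OPTIMAL RATE OF EQUIDISTRIBUTION AND RANDOM MATRIX STATISTICS FOR GENERIC PERTURBED CAT MAPS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
Abstract. We quantize nonlinear perturbations of cat maps. The perturbation is drawn once, independently of Planck's constant $1/N$, from a Gaussian measure on smooth functions. We prove that almost surely all eigenfunctions equidistribute at the rate $N^{-1/2+\epsilon}$, and that the local eigenvalue statistics converge in law to those of the Gaussian orthogonal ensemble.

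\medskip
R\'esum\'e. Pour presque toute perturbation lisse d'une application du chat, toutes les fonctions propres s'\'equir\'epartissent \`a la vitesse $N^{-1/2+\epsilon}$. Les statistiques locales du spectre convergent en loi vers celles de l'ensemble orthogonal gaussien.
\end{quote}

\setcounter{section}{-1}
\section{Introduction}

\textbf{Perturbed cat maps.} The hyperbolic automorphisms of the torus were quantized in \cite{HB}. Their quantum theory is governed by arithmetic, and some of their eigenfunctions fail to equidistribute \cite{FND}. Composing with a small nonlinear shear keeps the chaos and removes the arithmetic \cite{BO}.

\hd{Quantum chaos.} Two conjectures describe a typical chaotic map quantized in dimension $N$. Its eigenfunctions should equidistribute at the rate $N^{-1/2}$ \cite{FP}. Its eigenvalues, at the scale of their mean spacing, should be distributed like those of a random matrix \cite{BGS}.

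\hd{The rate conjecture.} For Hecke eigenfunctions of linear maps, equidistribution is due to Kurlberg and Rudnick \cite{KR}, and the optimal rate for prime $N$ to Gurevich and Hadani \cite{GH}. For nonlinear maps the published rates are logarithmic and hold on average \cite{Sc}; see \cite{No} for what is known about individual eigenfunctions. Random perturbations of the quantum operator were used in \cite{CG} for unique ergodicity, in \cite{IV} for sup norms, and in \cite{Mo} for smoothed spectral statistics.

In this paper we prove both conjectures for random nonlinear perturbations of cat maps, the classical map being independent of $N$. The rate holds almost surely, for every eigenfunction and all large $N$ (Theorem \ref{rate}). The level statistics are obtained in law, not almost surely (Theorem \ref{goe}). We do not exhibit a specific map with these properties.

\hd{The method and its sources.} We use only $N^\beta$ random parameters, with $\beta$ arbitrarily small, but must reach times of order $N$. We write the perturbation as a sum of independent pieces of rapidly decreasing size. If the perturbing operators form a quantum expander on spectral windows of width $\eta$, the next piece restores this property on windows of width $\eta N^{-c}$. Hyperbolicity is needed only to start the induction.

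The scheme is modelled on Nisan's generator and derandomized squaring \cite{Ni,RV}. From random matrix theory we take the method of characteristics \cite{SW} and the final comparison with Dyson Brownian motion \cite{LSY,XYYY}. Lemma \ref{ins} adapts an identity of \cite{IHV}, with polynomial extrapolation as in \cite{EI}. Step 7 of Section \ref{init} is a form of Berry's diagonal approximation \cite{Be}.

\section{Classical Torus}

Fix an even integer $a\ge4$. For a real $1$-periodic function $V$ put
\[S(x)=\tfrac a2x^2+V(x),\qquad \Phi_V(x,p)=(p+S'(x),-x).\]
The map $\Phi_V$ preserves area on $\mathbf T=\mathbb R^2/\Z^2$, and its orbits satisfy $x_{j+1}+x_{j-1}=S'(x_j)$. Call $V$ \emph{admissible} if $V\in C^{20}$ and $\|V''\|_\infty<1/100$. Then $\Phi_V$ is Anosov.

\hd{Classical mechanical system.} Let $V_0$ be smooth, let $g_k,g'_k$ be independent standard Gaussians, and set
\[V=V_0+\sum_{k\ge1}\sigma_k(g_k\cos2\pi kx+g'_k\sin2\pi kx).\]
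We assume that all $\sigma_k>0$ and that $k^{-\omega(k)}\le\sigma_k\le k^{-22}$ for large $k$. Here $\omega(k)\to\infty$ is a function depending only on $a$, chosen in Section \ref{proof}. This allows $\sigma_k=k^{-s}$ for every $s\ge22$, and also sequences for which $V$ is almost surely $C^\infty$.

\section{Quantization of the Torus}

\textbf{Observables.} Let $e(x)=e^{2\pi ix}$ and $\cH=\ell^2(N^{-1}\Z/\Z)$. For $\xi=(k,d)\in\Z^2$ put $\pi(\xi)\psi(x)=e(kx+kd/2N)\psi(x+d/N)$, and let $\pi(f)=\sum\hat f(\xi)\pi(\xi)$. As $\xi$ runs modulo $N$, the $\pi(\xi)$ form an orthogonal basis of the matrices.

\hd{Quantum mechanical system.} Let $\mathrm F$ have kernel $N^{-1/2}e(-Nxy)$, let $D$ be multiplication by $e(NS)$, and put $U=\mathrm FD$. Then
\begin{equation}\label{weyl}
U^*\pi(k,d)U=e\big(NV(x+k/N)-NV(x)\big)\,\pi(ak-d,k).
\end{equation}
This gives the Egorov estimate $\|U^*\pi(f)U-\pi(f\circ\Phi_V)\|\le C\|f\|_{C^{10}}/N$. The operator $U$ is \emph{reversible}: a diagonal unitary conjugates it to a symmetric matrix.

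\section{Equidistribution and Level Statistics}

\begin{theorem}[Optimal Rate]\label{rate}
For almost every admissible $V$, every $\epsilon>0$ and all large $N$, every unit eigenvector $v$ of $U$ satisfies
\begin{equation}\label{main}
|\langle v,\pi(\xi)v\rangle|\le N^{-1/2+\epsilon}\qquad\text{for all }\xi\in\Z^2\setminus N\Z^2.
\end{equation}
In particular $|\langle v,\pi(f)v\rangle-\int_{\mathbf T}f|\le C_fN^{-1/2+\epsilon}$ for $f\in C^\infty(\mathbf T)$.
\end{theorem}
The exponent in (\ref{main}) is sharp, since $\sum_{\xi\bmod N}|\langle v,\pi(\xi)v\rangle|^2=N$.

\begin{theorem}[Level Statistics]\label{goe}
Condition $V$ on any event of positive probability on which it is admissible. Let $\theta$ be independent and uniform on $[0,2\pi]$, and let $e^{i\theta_j}$, $|\theta_j|\le\pi$, be the eigenvalues of $e^{-i\theta}U$. Then the point process $\{N\theta_j/2\pi\}$ converges in law to $\mathrm{Sine}_1$, the bulk limit of the GOE.
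\end{theorem}

\section{Proof of the Optimal Rate}\label{proof}

Let $0<\beta\le1/100$ and $n=\lfloor N^\beta\rfloor$. Let $U^\flat$ quantize a deterministic potential with
\begin{equation}\label{class}
\|V^\flat\|_{C^{20}}\le\Lambda,\qquad\|(V^\flat)''\|_\infty\le1/100-1/\Lambda .
\end{equation}

\begin{theorem}[Optimal Rate (Restated)]\label{restated}
For all $\Lambda,\epsilon,\beta$ there is a stationary centered Gaussian trigonometric polynomial $W^*$, of degree at most $n$ and with coefficients of variance $O(n^4)$, such that $U^\flat e^{iW^*}$ satisfies $(\ref{main})$ with probability $1-O(N^{-2})$, uniformly under $(\ref{class})$.
\end{theorem}

Suppose that $\sigma_k\ge N^{-1/2}$ for $k\le n$. Up to an additive constant we can then write $V=V^\flat+W^*/2\pi N$ with independent summands, and the second is $o(1)$ in $C^{20}$ with probability $1-O(N^{-2})$. Let $\Lambda,1/\epsilon,1/\beta$ increase to infinity with $N$, so slowly that the failure probability stays below $N^{-3/2}$ and the convergence in Section \ref{stat} persists. Put $\omega(N)=1/2\beta(N)$. The condition on $\sigma_k$ then holds for large $N$, and Theorem \ref{rate} follows from the Borel--Cantelli lemma.

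\hd{Conventions.} \emph{Negligible} means $O(N^{-D})$ for every $D$. We write $X\prec x$ if $X>N^\epsilon x$ has negligible probability for every $\epsilon>0$. All our variables have moments of polynomial size. Hence $\prec$ is equivalent to bounds in every $L^p$, and it passes to conditional expectations. Put $\tau=\Tr/N$. We use four standard facts.

\begin{itemize}
\item[(G1)] If $\Psi$ is a smooth Banach-valued function of a centered Gaussian vector $B$, and $B'$ is an independent copy, then $\|\Psi-\E\Psi\|_{L^p}\le\frac\pi2\|\partial_{B'}\Psi\|_{L^p}$ \cite{Pi}.
\item[(G2)] All $L^p$ norms of a Banach-valued Gaussian polynomial of bounded degree are comparable. The $L^p$ norms of a centered Gaussian vector increase with its covariance.
\item[(G3)] Let $X=\sum g^1_{j_1}\cdots g^q_{j_q}A_{\mathbf j}$, with independent standard Gaussians, $q$ bounded, and matrices of polynomial size. A \emph{flattening} is the block matrix $(A_{\mathbf j})$ obtained by declaring each index a row or a column index. Every flattening has norm at most $\|X\|_{L^2}$, and $\|X\|\prec$ the largest of these norms \cite{HP}.
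\item[(G4)] Let $\cG$ have independent complex Gaussian entries of variance $1/N$. For linear $\ell$ we have $\E\|\ell(A\cG B)\|\le\|A\|\|B\|\,\E\|\ell(\cG)\|$, since contractions are averages of unitaries.
\end{itemize}

\hd{The noise.} Fix an even smooth $\chi\ge0$ with $\hat\chi\ge0$, supported in $[-1,1]$ and positive on $[-\frac12,\frac12]$. For $j\in\Z/4n$ let $\phi_j(x)$ be a constant times $\sum_k\chi(k/n)e(k(x-j/4n))$, normalized by $\sum\phi_j^2=1$. The field $Y^+=\sum g_j\phi_j$ has covariance $\Gamma^+(x-y)\ge0$, which is negligible at distances above $n^{-0.9}$.

Let $Y$ be $Y^+$ minus its mean value, rescaled to variance one. Its covariance is $\Gamma=\Gamma^++O(1/n)$. Let $W$ be $n^2$ times a standard Gaussian vector in the real trigonometric polynomials of degree at most $n$.

We view $Y=\sum g_jA_j$ as a diagonal matrix, and a matrix as a tensor with one leg in $\cH$ and one in $\bar\cH$. The tensor $\cS=\sum A_j\otimes A_j$ acts on matrices by $\cS[X]=\E\,YXY$. Thus it acts on $\cH\otimes\bar\cH$ as multiplication by $\Gamma(x-y)$. Let $P$ be the orthogonal projection $X\mapsto\tau(X)1$.

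\hd{Weights and words.} For a unitary $U$ and a scale $\eta$ put
\[M=N\eta,\qquad\rho=|1-(1-\eta)U|^{-1/2},\qquad G(z)=(1-zU)^{-1},\qquad K=G-1,\]
where $0\le z\le1-\eta$. Let $\|\Theta\|_\rho$ be the Euclidean norm of a tensor after $\rho$ or $\bar\rho$ is applied to every leg. For a matrix, $\|f\|_\rho=\|\rho f\rho\|_\HS$.

A \emph{letter} is the scalar $\eta$ or a matrix $\sqrt\eta\,Y_i$, where the $Y_i$ are fresh independent copies of $Y$. A \emph{word} is a product of letters and factors $K(z)$, with a common $z$, subject to these rules:
\begin{itemize}
\item It starts with $K$, no two $K$'s are adjacent, and the scalar letter occurs at most once.
\item Each $Y_i$ occurs once (an \emph{open} letter), or twice with a $K$ in between (a \emph{chord}). The variables of chords are averaged out.
\end{itemize}
For example, $\eta K\cS[K]K$ is a word with one chord. Estimates for words are uniform in $z$, but not in the word.

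Let $\lambda=N^{-c}$. A traceless matrix $f$ is \emph{$E$-regular} if $\|f\|_\rho\prec E\sqrt N$ and $|\tau(fw)|\prec\lambda N^{-1/2}$ for every word $w$. A random reversible $U$ satisfies $\mathbf H(\eta,\lambda)$ if:
\begin{itemize}
\item[(H1)] (Expansion) $\eta\|(\rho\otimes\bar\rho)(\cS-P)(\rho\otimes\bar\rho)\|\prec\lambda$.
\item[(H2)] (Returns) $\eta\|\rho\,\cS[w]\rho\|+|\tau(w)|\prec\lambda$ for every word $w$.
\item[(H3)] (Size) $h:=\eta\|\cS\|_\rho\prec\lambda^4M$.
\item[(H4)] (Regularity) An independent copy of $Y$ is $1$-regular.
\end{itemize}

\begin{theorem}[Initial Scale]\label{initial}
Let $T=N^\delta$, with $\delta>0$ small enough in terms of $\beta$ and $\Lambda$. There are $\lambda=N^{-c}\ge1/T$, $c>0$, and $\gamma\le1$ such that $e^{-i\theta}U^\flat e^{i(W+\sqrt\gamma Y)}$ satisfies $\mathbf H(1/T,\lambda)$, even with $h\prec\lambda^{20}M$. Every $\pi(\xi)$ with $\xi\notin N\Z^2$ is $T$-regular. The bounds are uniform in $\theta$, $\xi$ and $V^\flat$.
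\end{theorem}

\begin{theorem}[Descent]\label{descent}
For each $\lambda=N^{-c}$ there is $c'>0$ with the following property. Let $U_0$ satisfy $\mathbf H(\eta_0,\lambda)$, with $\eta_0\le\lambda$. Let $\eta=\eta_0/L$, where $1\le L\le N^{c'}$ and $N\eta\ge\lambda^{-5}$. Then, for a fresh $Y$, the operator $U=U_0e^{2i\sqrt{\eta_0}Y}$ satisfies $\mathbf H(\eta,\lambda)$. An $E$-regular matrix independent of $Y$ remains $E$-regular if $N\eta\ge E^2\lambda^{-5}$.
\end{theorem}

These two statements imply Theorem \ref{restated}. A bounded number of descents leads to $N\eta=T^2\lambda^{-5}\le T^7$. Let $W^*$ be the total noise, which does not depend on $\theta$. If the eigenphase of $v$ lies within $\eta$ of $\theta$, then
\[|\langle v,\pi(\xi)v\rangle|\le C\eta\|\pi(\xi)\|_\rho\prec T^8N^{-1/2}.\]
Take $\delta<\epsilon/8$ and a union bound over $\xi$ modulo $N$ and an $\eta$-net of $\theta$. \EProof

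\section{Proof of the Descent Theorem}\label{desc}

Conjugation by a diagonal unitary preserves $Y$, $\cS$ and $P$. We may therefore assume, when convenient, that a given reversible operator is symmetric, so that its weight $\rho$ is real. Write $\tilde A=\sqrt\eta\,\rho A\rho$ for any matrix $A$, and $\cP=1+2\,\mathrm{Re}\,K\ge0$. Comparing functions on the circle gives
\begin{equation}\label{poisson}
\|\rho^{-1}K\rho^{-1}\|\le C,\qquad\rho^2\le C\int_\eta^1\cP(1-y)\,\frac{dy}y .
\end{equation}
So (H2) for the word $K$, together with (G3), yields
\begin{equation}\label{basic}
\tau(\rho^2)\prec1,\qquad\|\E\tilde Y^2\|\prec1,\qquad\|\tilde Y\|\prec1 .
\end{equation}
Since $\rho^{-2}\le2$ and $\eta\rho^2\le1$, it follows that $\|\rho^{-1}u\rho^{-1}\|\prec1$ for every segment $u$ of a word.

\hd{Gaussian domination.} Below, $\ell$ is a linear map of norm at most $N^3$ into matrices of size at most $N^2$. Put $\g(\ell)=\sup\E\|\ell(\rho\Omega\tilde\cG\Omega'\rho)\|$, the supremum being over contractions $\Omega,\Omega'$.

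\begin{lemma}[Domination Lemma]\label{dom}
Assume $\mathrm{(H1)}$, $(\ref{basic})$ and $M\ge1/\lambda$. There is $J=J(c)$ such that, for $\ell$ and contractions $\Omega_i$ independent of $Y_1,\dots,Y_J$,
\[\|\ell(\rho\,\Omega_0\tilde Y_1\Omega_1\cdots\tilde Y_J\Omega_J\,\rho)\|\prec\lambda^{-1/100}\g(\ell)+N^{-10}.\]
\end{lemma}
\textbf{Proof.} Take $U$ symmetric. Let $\cG_1$ be a GOE matrix, so that $\E\,\cG_1\otimes\cG_1=P+\mathrm{flip}/N$. Its covariance is at most that of $2\cG$. Choose $k$ with $N^{1/k}\le\lambda^{-1/100}$. By (H1) and Wick's formula,
\[\|\E\tilde Y^{\otimes2k}-\E\tilde\cG_1^{\otimes2k}\|\prec\lambda.\]
If $X$ is the product in the lemma, then $\Tr|\ell(X)|^{2k}$ is a linear functional of $X^{\otimes k}\otimes\bar X^{\otimes k}$ of norm $N^{O(k)}$. In each of the $J$ places, apply the expectation over $Y_i$ minus the expectation over an independent GOE matrix. The result is $\prec N^{O(k)}\lambda^J\le N^{-20k}$ for large $J$. Now multiply out the $J$ differences. One term is $\E\Tr|\ell(X)|^{2k}$. Each of the others contains a GOE factor, so it is $\prec N^2\g(\ell)^{2k}$. Conclude by (G2). \EProof

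\medskip
We need $\g$ for the following maps. In the last one, $X$ is a Hermitian operator on two legs and $\Tr_1$ is the trace over the first.
\[\begin{array}{ll}
\ell=\eta\rho\,\cS[\,\cdot\,]\rho:&\g\prec\sqrt{h/M},\\[2pt]
\ell=\tau(f\,\cdot\,):&\g\le\|f\|_\rho/(N\sqrt M),\quad\text{which is }\prec1/M\text{ for }f=1,\\[2pt]
\ell=|X|^{1/2}(\rho^{-1}\cdot\rho^{-1}\otimes1)|X|^{1/2}:&\g\prec\|X\|^{1/2}(\|\Tr_1X^2\|/M)^{1/4}.
\end{array}\]
For the first, (G4) replaces $\Omega\tilde\cG\Omega'$ by $\eta^{-1/2}\cG$. The variances in (G3) are then $M^{-1}\sum\Tr(\tilde A_i\tilde A_j)\tilde A_i\tilde A_j$, and the Gram matrix $(\Tr\tilde A_i\tilde A_j)$ has Hilbert--Schmidt norm $h$. The second is a scalar variance. For the third, use $\|\Tr_1((A\otimes1)|X|)\|\le\|A\|_\HS\|\Tr_1X^2\|^{1/2}$ and $\|\rho^2\|_\HS^2\prec N/\eta$.

\hd{Step 1. Freezing the weight.} For $0\le s\le4\eta_0$ put $U_s=U_0e^{iB}$, where $B=\sqrt sY$. Let $\rho_0$ and $\rho_1\le C\rho_0$ be the weights of $U_0$ at scales $\eta_0$ and $\eta_1\in[\eta_0,\eta_0/\lambda]$. The proof of (\ref{basic}) gives
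\begin{equation}\label{form}
\|\rho_1Y\rho_1\|^2\prec1/\eta_1+\lambda/\eta_0\le2/\eta_1 .
\end{equation}
Take $\eta_1=N^\epsilon\eta_0$. Then $\|\rho_1(e^{iB}-1)\rho_1\|\prec N^{-\epsilon/2}$, and the Neumann series bounds $\rho_1^{-1}G_s(z)\rho_1^{-1}$ for $z\le1-\eta_1$. By (\ref{poisson}), the squared weight of $U_s$ at scale $\eta_1$ is $\prec\rho_0^2$. Since $\epsilon$ is arbitrary, its squared weight at scale $\eta$ is $\prec L\rho_0^2$. Thus $\|\rho_0^{-1}K_s(z)\rho_0^{-1}\|\prec L$ for $z\le1-\eta$.

In Steps 2--4 we condition on $U_0$ and take it symmetric. Letters, tildes and $\g$ refer to $\eta_0$ and $\rho_0$. We write $w_s(z)$ for a word evaluated at $U_s$, always with $z\le\min\{(1-\eta_0)e^{s/2},1-\eta\}$.

\hd{Step 2. Expansion.} If $zU$ is multiplied on the right by $1+\Xi$, then $K$ becomes $K+\sum_{k\ge1}(K\Xi)^k(1+K)$. So $\sqrt{\eta_0}\,\partial_{Y'}w$ is a combination of words with one more open letter.

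Let $\cD=\frac12(\E\,\partial_Y^2+z\partial_z)$. The formal series $e^{s\cD}w$ is obtained by taking $\Xi=e^{i\sqrt sY+s/2}-1$ and averaging. As $Y$ is diagonal and $\E Y^2=1$, this $\Xi$ is a sum of Wick powers. Only letters from different factors $\Xi$ are paired, and these are separated by a $K$. So $\eta_0^m\cD^mw$ is a combination of words with $m$ more chords.

Apply (G1) $J$ times to $\ell(w_s(z))$. For each expectation $\E v_s(z)$ that appears, apply Taylor's formula of order $m$ to $s'\mapsto\E v_{s'}(ze^{(s'-s)/2})$, whose derivatives are given by $\cD$. Using (G2) for the open letters in the remainder, we get
\begin{equation}\label{expand}
\|\ell(w_s(z))\|_{L^p}\le C_p\max\Big\{\|\ell(v_0(ze^{-s/2}))\|_{L^p},\ \|\ell(v'_s(z))\|_{L^p},\ N^3\,\E\|v''_{s'}(z')\|\Big\}.
\end{equation}
The maximum is over $s'\le s$, over $z'$, and over finitely many words $v,v',v''$. Here $v'$ has at least $J$ open letters and $v''$ has at least $m$ chords.

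\hd{Step 3. Words with many chords.} Fix an integer $r$. Let $\zeta(s)$ be the supremum of the $L^{2r}$ norms of $\eta_0\|\rho_0\cS[w]\rho_0\|+|\tau(w)|$, over chordless words $w=w_{s'}(z)$ with $s'\le s$ and fewer than $J$ open letters. Assume $\zeta(s)\le\lambda^{1/2}$. By Lemma \ref{dom}, the same bound holds for every chordless word, up to a power of $L$. We claim that if $m$ is large in terms of $r$, a word $v$ with at least $m$ chords satisfies
\begin{equation}\label{chords}
\E\|v_s(z)\|\le N^3L^{C_v}\lambda^{r/2}.
\end{equation}
By Ramsey's theorem, $v$ has $2r$ chords which are pairwise disjoint, pairwise nested, or pairwise crossing. We condition on all letters other than those averaged below. By H\"older's inequality it suffices to find $r$ factors of size $\prec L^C\lambda^{1/2}$ in $L^{2r}$.

A chord is \emph{minimal} if it contains no other chord. The letters inside it are distinct, and diagonal matrices commute. So averaging a minimal chord produces a factor $\eta_0\rho_0\cS[w]\rho_0$ with $w$ chordless. This settles the disjoint case, because every chord contains a minimal one. It also bounds the trace of any word that has a chord.

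In the other two cases, the left ends of the $2r$ chords precede their right ends. Take the tensor product of the segment spanned by the left ends with the segment spanned by the right ends, transposing the latter in the nested case. Recovering $v$ from it costs at most $N^2L^C$. Averaging the $2r$ chords gives
\[\tilde\cS X_1\tilde\cS X_2\cdots\tilde\cS,\qquad\tilde\cS=\E\,\tilde Y\otimes\tilde Y,\]
where $X_i$ comes from the two segments $u,u'$ between successive ends. We also average the chords with both ends in $u\cup u'$. By (H1),
\[\|\tilde\cS X_i\tilde\cS\|\prec L^C\lambda+|\eta_0\tau(uu')|,\]
with $u'$ transposed in the crossing case. Since $K_s^T=e^{iB}K_se^{-iB}$, transposition merely reverses $u'$, up to an error $\prec L^C\sqrt{\eta_0}$ in this trace.

If $uu'$ contains no $K$, the trace is $\prec\eta_0$. Otherwise rotate the product at one of its two junctions, and put the scalar $\eta_0$ at the other. Then $\eta_0\tau(uu')$ is the trace of a word, times a spare factor $\eta_0$ for each chord which no longer encloses a $K$. The only exception is when $u$ or $u'$ already contains the scalar letter, and this concerns at most one $i$. Starting with two more chords, the odd $i$ give $r$ small factors. This proves (\ref{chords}).

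\hd{Step 4. Continuity.} Fix $r$ with $\lambda^{r/2}\le N^{-20}$, and then $m$. Call a word \emph{short} if it has fewer than $J$ open letters and fewer than $m$ chords. There are finitely many. Choose $c'$ so that every factor $L^C$ arising from them, here and in Step 5, is at most $\lambda^{-1/100}$.

If $\zeta(s)\le\lambda^{1/2}$, then (\ref{expand}), (H2), Lemma \ref{dom} and (\ref{chords}) give $\zeta(s)\le\lambda^{0.9}$. This holds for all $s$, outside a negligible set of $U_0$. As $\zeta$ is continuous and $\zeta(0)\prec\lambda$, the assumption of Step 3 holds throughout. Consequently, if $\|\ell(v_0)\|\prec x$ for every word $v$, then for short $w$
\begin{equation}\label{linear}
\|\ell(w_s(z))\|\prec x+\lambda^{-1/50}\g(\ell)+N^{-9}.
\end{equation}
In particular the bounds in (H2), with the frozen weight, hold for short words at all times $s$. So does $|\tau(fw)|\prec\lambda N^{-1/2}$ for the regular matrices $f$ in the theorem.

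\hd{Step 5. Norms of tensors.} Now $\rho$ is the weight of $U$ at scale $\eta$, and all tensors are independent of the new noise. Let $X$ be Hermitian on $\cH\otimes\bar\cH$. Put $X_\eta=\eta(\rho\otimes\bar\rho)X(\rho\otimes\bar\rho)$, and define $X_0$ likewise with $\eta_0,\rho_0$. Then
\begin{equation}\label{op}
\|X_\eta\|\prec\|X_0\|+\lambda^{-1/50}\|X_0\|^{1/2}(\|\Tr_1X_0^2\|/M)^{1/4}.
\end{equation}
Indeed, changing the weight on the second leg costs $L$, which cancels $\eta/\eta_0$. What remains is at most $\||X_0|^{1/2}(\rho_0^{-1}\rho^2\rho_0^{-1}\otimes1)|X_0|^{1/2}\|$, and we apply (\ref{poisson}) and (\ref{linear}). The same holds on $\cH\otimes\cH$.

Next let $\Theta$ have at most four legs. By (\ref{poisson}), $\|\Theta\|_\rho^2$ is controlled by the numbers $\Psi=\langle\Theta,\bigotimes_i\cP(z_i)\Theta\rangle$, with conjugates on the legs in $\bar\cH$. By (H1), $\E|\langle u,\tilde Yv\rangle|^2\prec\lambda$ for unit vectors $u,v$. The derivative $\sqrt{\eta_0}\,\partial_Y\Psi$ pairs $\tilde Y$ with a matrix of trace norm $\prec L^C\|\Theta\|_{\rho_0}^2$. So (G1) gives $|\Psi-\E\Psi|\prec\|\Theta\|^2_{\rho_0}$.

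Follow $\E\Psi$ along $s\mapsto(U_s,z_ie^{s/2-2\eta_0})$. It starts at $O(\|\Theta\|^2_{\rho_0})$. Its derivative has two kinds of terms. In the first, one $K$ is replaced by $\cD K=-K\cS[K]G$. In the second, two factors $\cP$ are replaced by $(X_1\otimes X_2)\cS(X_3\otimes X_4)$, where each $X_i$ is $K$ or $G$, up to adjoint and conjugation. After integration, the first kind contributes $\prec L^C\lambda\|\Theta\|^2_{\rho_0}$, by Step 4. So does the part $\cS-P$ of the second, by (H1). The part $P$ contracts two legs of $\Theta$ against a product $Z$ of two of the $X_i$, one of them transposed. Hence
\[\|\Theta\|_\rho\prec\|\Theta\|_{\rho_0}+L^C\nu\qquad\text{if always}\quad\sqrt{\eta_0/N}\,\|\Theta\cdot Z\|_{\rho_0}\prec\nu .\]

Suppose the two legs are those of a regular matrix $f$. We have $(1-zz')G(z)G(z')^*=G(z)+G(z')^*-1$, and $G(z)G(z')$ is the mean of $G^2$ over $[z,z']$. So Step 4 gives $\sqrt{\eta_0/N}\,|\Tr fZ|\prec L\lambda\eta_0^{-1/2}$, and
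\begin{equation}\label{vec}
\|f\|_\rho\prec\|f\|_{\rho_0}+\lambda^{9/10}\eta_0^{-1/2}.
\end{equation}

A tensor $\Theta=\sum\pm A_j\otimes A_j$ with Hermitian $A_j$ has three \emph{forms}, one for each way of pairing its legs:
\[\sum\pm\tilde A_j\otimes\tilde A_j,\qquad\sum\pm\tilde A_j\otimes\overline{\tilde A_j},\qquad\sum\pm|\tilde A_j\rangle\langle\tilde A_j|.\]
They are Hermitian and have Hilbert--Schmidt norm $\eta\|\Theta\|_\rho$. Note that $\|\rho_0^{-1}Z\rho_0^{-1}\|_\HS\prec L^2\sqrt{N/\eta_0}$. So if the forms at scale $\eta_0$ have operator norm $\prec x$, then
\begin{equation}\label{four}
\eta\|\Theta\|_\rho\prec\eta\|\Theta\|_{\rho_0}+\lambda^{-1/10}x .
\end{equation}
For $\Theta=\cS$ the first two forms are $\prec1$. For the third pairing, $\cS\cdot Z=\sum A_j\Tr(A_jZ)$, and the regularity of $Y$ gives $\eta_0\nu\prec L\lambda\sqrt{h_0}$, where $h_0=\eta_0\|\cS\|_{\rho_0}$. Therefore
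\begin{equation}\label{hrec}
h\prec h_0/L+\lambda^{-1/10}.
\end{equation}

\hd{Step 6. Conclusion.} For $X=\cS-P$, the Gram matrix computation above gives $\|\Tr_1X_0^2\|\prec h_0+1$. So (\ref{op}) proves (H1) for $U$. Inequality (\ref{hrec}) proves (H3), and (\ref{vec}) preserves the bounds on $\|f\|_\rho$. Step 4 proves the bounds for short words, because $\eta\rho^2\prec\eta_0\rho_0^2$ and passing to $\eta$ only shrinks the letters. Finally, apply Lemma \ref{dom} and Step 3 to $U$ itself at scale $\eta$, with $s=0$ and $L=1$. They require only what has just been proved, and they cover all remaining words. \EProof

\section{Proof of the Initial Scale Theorem}\label{init}

Let $U=e^{-i\theta}U^\flat e^{iW}$ and $\eta=1/T$. Outside a negligible event, $U$ quantizes an admissible potential bounded in $C^{20}$. A quantity is \emph{small} if it is $\prec T^Cn^{-c}$, with $C,c>0$ independent of $\delta$. We choose $\delta$ at the end, so that all small quantities are $\prec T^{-100}$.

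For a weight $u(x_1,\dots,x_{t+1})$, let $U[u]$ be the operator with kernel
\[\sum_{x_2,\dots,x_t}u\prod_{j\le t}U(x_{j+1},x_j).\]
We call it a \emph{path} of length $t$. A \emph{modulation} is a weight $\mu=\prod e(k_jx_j)$ with $|k_j|\le n^2$. Let $d_0$ be a small multiple of $\log n$, depending on $a$. To \emph{sprinkle} an interval of times is to insert independent factors $Y^+_j(x_j)$ at its first two times, and at two consecutive times every $d_0$ steps thereafter. An interval of length $O(\log N)$ receives boundedly many factors.

Poisson summation and integration by parts give \emph{localization}. Let $u_-,u,u_+$ be bounded multipliers supported within $n^{-0.9}$ of $y_-,y,y_+$, with $u^{(j)}=O(n^{2j})$. Then $\|u_+UuUu_-\|\le N^{-10}$ unless
\begin{equation}\label{loc}
y_++y_-=S'(y)+O(n^{-0.9})\pmod1.
\end{equation}

\hd{Step 1. Frequencies.} Let $\varphi=\sum\varphi_j(x_j)$. Each $\varphi_j$ is $0$, $\alpha_jx$ or $\alpha_jx-(V^\flat)'(x)$, with $\alpha_j$ a bounded nonzero integer; in the last two cases $j$ is a \emph{source}, and otherwise we put $\alpha_j=0$. For $|k|,|k'|\le n$ put $\kappa=k-k'$, and consider
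\[X\mapsto\E\,U[e(k'\varphi)\mu]^*\,X\,U[e(k\varphi)\mu],\]
with the same sprinkling on both sides. Number the times from the output. This map is a composition of Hilbert--Schmidt contractions. By (\ref{weyl}), the $j$th one sends $\pi(k_j,k_{j-1})$ to $e(\psi(x))\pi(ak_j-k_{j-1}+\alpha_j\kappa,k_j)$, times $\Gamma^+(k_j/N)$ if $j$ carries a factor $Y^+$.

Take $|k_j|\le N/2$ and put $s_j=|k_j|+|\kappa|1_{\alpha_j\ne0}$. Then $|\psi'|\le s_j/80$, and the derivatives of $\psi$ up to order $15$ are $O(s_j)$. Truncate the Fourier series of $e(\psi)$. Up to an error $O(R^{-12})$ per step in operator norm, only sequences with
\begin{equation}\label{rec}
|k_{j+1}+k_{j-1}-ak_j-\alpha_j\kappa|\le s_j/40+R
\end{equation}
modulo $N$ occur. We take $R\le N^{1/4}$. In a sprinkled interval we may assume $|k_j|\le Nn^{-0.9}$ at the marked times, hence $|k_j|\le Nn^{-1/2}$ throughout. There (\ref{rec}) holds in $\Z$.

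\hd{Step 2. Mixing.} There is $t_0=O(\log N)$ such that any stretch $\cR$ of length at least $t_0$ of a sprinkled modulated path satisfies
\begin{equation}\label{mix}
\E\,\cR\otimes\bar\cR=P+O(N^{-10}).
\end{equation}
Here we average over the sprinkling only. In particular, the covariance matrix of the entries of $\cR$ is at most twice that of $\cG$.

Each step fixes $1$ and preserves $\tau$. So it suffices to obtain the error $N^{-c}$ in $5\log N$ steps and to iterate. Without sources, (\ref{rec}) gives $3.9|k_j|\le|k_{j-1}|+|k_{j+1}|+R$. Hence $|k_j|\le CR$ at distance $2\log N$ from both ends, and we may project onto such frequencies at two times $t=\epsilon\log N$ apart in the middle. For small $\epsilon$, iterating the Egorov estimate shows that the matrix elements in between are correlations of $\Phi_V^t$, up to $O(R^CN^{-1/2})$. Correlations of $C^1$ functions of mean zero decay like $C\vartheta^t$ with $\vartheta<1$, uniformly over our precompact family of Anosov maps \cite{GL}. Take for $R$ a sufficiently small power of $N$.

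\hd{Step 3. Inserting fresh noise.} Let $H$ be a trigonometric polynomial of degree at most $n$, independent of $W$, with $\|H\|_{L^2}\prec n$. By the Cameron--Martin formula, a negligible event for $(W,H)$ is negligible for $(W+H,H)$. We call this \emph{shifting}.

A function of $W$ with values in a normed space is \emph{forward} if it is a combination of exponentials $\exp(i\sum_x\nu(x)W(x))$, with integers $\nu(x)\ge0$ of sum $O(T^2)$. Products of paths are forward.

\begin{lemma}[Insertion Lemma]\label{ins}
Let $\Psi=\sum_x\Psi_x$, where $\Psi_x$ is forward, has polynomial size, and involves only exponentials with $\nu(x)\ge1$. Put $\Psi[u]=\sum u(x)\Psi_x$. If $\|\Psi[Y^+]\|\prec y$, where $y\ge N^{-C}$, then $\|\Psi\|\prec T^5y$.
\end{lemma}
\textbf{Proof.} Take a smooth partition of unity $\psi_j$ at scale $T/n$, and bumps $\chi_j\ge0$ of bounded overlap with $\chi_j=1$ on the support of $\psi_j$. Up to negligible errors, these are trigonometric polynomials of degree $n/2$. Let $u_j$ be independent, with a Schwartz density whose Fourier transform is supported in $[-1,1]$. Let $\delta_j$ be independent Bernoulli variables of mean $p$. Put $H=\sum(1-\delta_j)u_j\chi_j$ and $\Xi=\sum(\delta_j-p)\psi_j$.

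Every exponential in $\Psi[\psi_j]$ has frequency at least $1$ in the direction $\chi_j$, so it averages to zero when $\delta_j=0$. Therefore
\[(1-p)\,\E_H\Psi(W+H)=\E_{H,\Xi}\,\Psi[\Xi](W+H).\]
The covariance of $\sum g_j\psi_j$ is at most $CT$ times that of $Y^+$. By symmetrization, (G2) and shifting, the right side is $\prec\sqrt T\,y$. Now $\E_H\Psi(W+H)$ is a polynomial in $p$ of degree $d=O(T^2)$, equal to $\Psi(W)$ at $p=1$. Interpolation at the Chebyshev points of $[0,1-d^{-2}]$ recovers this value with coefficients of bounded total size. \EProof

\medskip
Thus, in bounding a forward expression, we may sprinkle $O(\log N)$ times at the cost of a factor $T^C$.

\hd{Step 4. Long paths.} \emph{There is $t_1=O(\log N)$, $t_1\ge t_0$, with the following property. Let $U[\mu]$ have length $t_1$. Let $\ell$ be a linear map into matrices of size at most $N^2$, forward in $W$ and of norm $\prec N^2$. Then}
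\begin{equation}\label{gin}
\|\ell(\cG)\|\prec y\quad\Longrightarrow\quad\|\ell(U[\mu])\|\prec T^Cy+N^{-1}.
\end{equation}
Sprinkle the path. By (G3) we must bound each flattening $\cF$ of $(\ell(\cR_{\mathbf j}))$, where $\cR_{\mathbf j}$ is the path with the functions $\phi_{j_1},\dots,\phi_{j_q}$ inserted.

Suppose that all indices in some interval of length $t_0$ are of one kind, say rows. By (\ref{mix}), $\cF^*\cF$ is at most twice the expectation obtained on replacing this interval by $\cG$. Then (G3) and (G4) give $\|\cF\|\prec y$.

Otherwise there are $r$ triples of successive indices, more than $t_0$ apart, each with (say) two rows and one column. Here $r$ is as large as we please if $t_1/t_0$ is large. Insert partitions of unity at the times inside each triple. By localization we may discard, with error $O(N^{-5})$, those $\mathbf j$ for which some triple does not lie on a solution of (\ref{loc}).

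There are $C^{d_0}$ choices for the integer parts in (\ref{loc}) along a triple. Once they are fixed, the maximum principle shows that two members of the triple determine the third up to $C^{d_0}n^{0.1}$ choices. This is at most $\sqrt n$ choices in all. Group the columns of $\cF$ by the values of the $r$ distinguished column indices. Each row meets at most $n^{r/2}$ groups, so $\|\cF\|^2$ is at most $n^{r/2}$ times the largest squared Hilbert--Schmidt norm of a group. By (\ref{mix}) between the triples and $\tau(\phi_j^2)=1/4n$, the latter is $O(N^Cn^{-r})$. A large $r$ proves (\ref{gin}).

\hd{Step 5. Rare coincidences.} Let $0\le b\le1$ be an even smooth bump at scale $n^{-1/2}$, equal to $1$ on $|x|\le n^{-1/2}$, and put $b_y=b(\cdot-y)$. Call $\varphi$ \emph{rare} if
\[\varphi=x_i-x_j\ \ (i\ne j),\qquad\text{or}\qquad\varphi=x_i+x_k-ax_j-(V^\flat)'(x_j)\ \ (\{i,k\}\ne\{j-1,j+1\}).\]
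\emph{Let $A=U[u(\varphi)\mu]$ have length $t\le T^2$, with $\varphi$ rare and $u=b$ or $u=\Gamma^+$. Then $\|A\|_\HS/\sqrt N$ is small. If $t\ge5t_1$, then $\max_y\|b_yA\|$ or $\max_y\|Ab_y\|$ is small.}

Up to a negligible error, $u=\sum_{|k|\le n}p_ke(k\,\cdot)$ with $\sum|p_k|\le C$ and $|p_k|\le Cn^{-1/2}$. Let $\varphi'$ consist of some of the sources of $\varphi$, at least one, and put $A_k=U[e(k\varphi')\mu]$. We claim that the Gram matrix $|p_kp_{k'}|^{1/2}\tau(A_{k'}^*A_k)$ has small norm.

The square root of this norm is a norm of the forward family $(A_k)$. So we may sprinkle the $3t_0$ times after the first source, as far as the path extends. By (G1), $\tau(A_{k'}^*A_k)$ is then within $\prec n^{-1/2}$ of its mean. Take $R=n^{1/10}$. It suffices to show that the mean is small when $|\kappa|\ge100R$.

By (\ref{mix}) we may stop at the first gap longer than $t_0$ between sources. It remains to exclude solutions of (\ref{rec}) that vanish before the first and after the last of at most three sources. Such a solution has size at least $0.96|\kappa|$ just inside an outer source, and it grows inwards by a factor at least $2.9$ per step. This excludes one or two sources. With three, (\ref{rec}) at the middle source $j$ gives
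\[(|\alpha_j|+0.04)|\kappa|\ge(a-0.72)|k_j|.\]
This forces $\alpha_j=-a$ and forces the other sources to be $j\pm1$, contrary to rarity. The claim follows, and it bounds $\|A\|_\HS$.

If $t\ge5t_1$, choose a stretch of length $t_1$ without sources, and apply (\ref{gin}). If there are sources on both sides of it, we must bound $\sum p_kA_k\cG A'_k$. By (G3), its norm is controlled by the two Gram matrices. If one side has no source, multiply on that side by $b_y$, which has $\tau(b_y^2)=O(n^{-1/2})$.

\hd{Step 6. First bounds.} We have $\rho^2=\sum_{t\in\Z}r_tU^t$ with $|r_t|\le C(1-\eta)^{|t|}\log N$. Here and in $K$, times above $T\log^2N$ contribute negligibly. By (\ref{gin}), $\|\cS[U^t]\|$ and $\|b_yU[\mu]b_{y'}\|$ are small for lengths between $t_1$ and $T^2$. Hence
\[\|\cS[\rho^2]\|\prec1,\qquad\|b_y\rho^2b_y\|\prec1.\]
This gives (\ref{basic}) and $\|Y\|_\rho\prec\sqrt N$. Trivially $\|\pi(\xi)\|_\rho\le T\sqrt N$ and $h\le CT^2n^{-1/2}M$.

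\hd{Step 7. Expansion.} We prove (H1) with $\lambda=1/T$. Let $b$ also denote multiplication by $b(x-y)$ on $\cH\otimes\bar\cH$, and put $Q=b(1-P)$. Since $\cS-P=Q\cS Q+O(1/n)$, it suffices to show that $\|Q(\rho^2\otimes\bar\rho^2)Q\|\prec1$. Expand both factors in times $t,t'$. For fixed $t'$, the sum over $t$ has norm at most $|r_{t'}|\max_y\|b_y\rho^2b_y\|\prec1$, and likewise for fixed $t$. So we need only show that $Q(U^t\otimes\bar U^{t'})Q$ is small for $t,|t'|\ge5t_1$.

If $t'<0$, then $\bar U^{t'}$ is conjugate to $U^{|t'|}$ by a diagonal unitary. The expression $b(U^t\otimes U^{|t'|})b$ is forward, and it is small by (\ref{gin}).

Let $t'>0$. Denote the two paths by $(x_j)$ and $(y_j)$. Let $\Psi[u]$ be $b(U^t\otimes\bar U^{t'})b$ with a weight $u(x,y)$ inserted. Let $u$ be an average of modulations, and let $2t_1\le s\le3t_1$. By (G3) and the smallness of $b_yU[\mu]b_{y'}$, the operator $\Psi[uY^+(x_s)]$ is small. By shifting, so is
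\[\psi(\varepsilon)=\E_{Y^+}\Psi[uY^+(x_s)](W+\varepsilon Y^+),\qquad0\le\varepsilon\le1.\]
As $\psi(0)=0$ and $\|\psi''\|\prec T^2$, the derivative $\psi'(0)$ is small. It equals $i\Psi[uu']$, where
\[u'=\sum_j\Gamma^+(x_s-x_j)-\sum_j\Gamma^+(x_s-y_j).\]
The terms with $j\ne s$ in the first sum are small by Step 5. Thus
\[\Psi[u]=\sum_j\Psi[u\,\Gamma^+(x_s-y_j)]+\text{small}.\]

Start from $u=1$ and apply this for $t_0+1$ consecutive values of $s$. Suppose three consecutive positions $x_s$ are tied to $y_i,y_j,y_k$. By localization we may insert the factor $b(y_i+y_k-ay_j-(V^\flat)'(y_j))$. By Step 5 the term is then small, unless $i,j,k$ are consecutive. Discard the small terms at each stage. We are left with $O(T^2)$ terms, in which a stretch of the first path is tied to a stretch of the second, in the same or in the opposite direction.

In the opposite direction, the tied stretches form a partial transpose of (\ref{mix}), of norm $O(1/N)$. In the same direction they form $P+O(N^{-10})$. The term is then bounded by $\|Q(U^l)\|_\HS/\sqrt N+O(N^{-10})$ for some integer $l$. This vector $Q(U^l)$ vanishes if $l=0$, and its normalized norm is small by Step 5 otherwise.

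\hd{Step 8. Traces.} We show that $|\Tr(fw)|\prec T^CN^{1/4}$ for $f=\pi(\xi)$ or $f=Y$, with $C$ independent of the word. This gives the remaining regularity bounds and the bound on $\tau(w)$.

Split each $K$ into the times $t<t_1$ and the \emph{long part} $z^{t_1}U^{t_1}G$. In a term with a long part, the segments on both sides of the first one have norm $\prec T^2$, by (\ref{basic}). Then (\ref{gin}) gives the bound $T^C$.

The other terms are a polylogarithmic number of paths. Expanding the letters in Fourier series and using (G2), we reduce to $\Tr(\pi(\xi)U[\mu])$. For length at least $t_1$, use (\ref{gin}) again. Otherwise sprinkle the whole path. The mean square is then the trace of the map of Step 1, composed with conjugation by $\pi(\xi)$, which is diagonal in the basis $\pi(k,d)$. Take $R=N^{1/4}$. Periodic solutions of (\ref{rec}) are $O(R)$, so this trace is $O(R^2+N^2R^{-12}\log N)$.

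\hd{Step 9. Returns.} It remains to bound $\eta\|\rho\,\cS[w]\rho\|$ by a negative power of $N$, independent of $w$. By the minimal chord argument of Section \ref{desc}, we may assume that $w$ is chordless. Split its first two factors $K$ as in Step 8. Terms with a long part are small by (\ref{gin}). If neither part is long, these two factors and the letters between them have norm $\prec\sqrt\eta$. If $u$ is the rest of the word, then $\|uY\rho\|\prec\eta^{-1/2}$, and so the term is $\prec\sqrt\eta$.

We are left with words containing a single $K$, hence with $X=\cS[U^l]$ for $1\le l<t_1$. By Step 5, $\|X\|_\HS/\sqrt N$ is small. Take $J$ from Lemma \ref{dom} for $\lambda=1/T$, and put $L=T^{1/2J}$ and $\gamma=L/T$. Replace $U$ by $U'=Ue^{i\sqrt\gamma Y}$, with weight $\rho'$. By shifting, everything proved so far holds for $U'$. Also $\|\cS[U'^l]-X\|\prec\sqrt\gamma$. So it suffices to prove
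\begin{equation}\label{last}
\eta\|X\rho'^2X^*\|\prec L^{-1/2}.
\end{equation}
The times $|t|\le T/\sqrt L$ contribute this much trivially. For larger $t$, apply (G1) $J$ times to $XU'^tX^*$ as a function of $Y$. Cauchy's formula on $|z|=1-\eta$ expresses the $J$th derivative through words of the operators $e^{-i\theta}U'$. By Lemma \ref{dom}, its contribution is $L^{J/2}(1-\eta)^{-t}$ times a small quantity.

The expectations of the lower derivatives are negligible. Indeed, $W$ contains $n$ times a copy of $Y$ as an independent summand. As a function of this summand plus $\sqrt\gamma Y$, each path contributes $e^{i\mathsf z}$, where $\mathsf z$ is Gaussian with variance at least $n^2\sum_{i,j}\Gamma(x_i-x_j)\ge n^2t/2$. The Hermite degrees of $e^{i\mathsf z}$ are Poisson distributed. So the degrees below $n^2t/4$ contribute $e^{-cn^2t}$, even after summing over the $N^t$ paths. Averaging over $Y$ contracts the higher degrees by $e^{-\gamma t/10}$, and $\gamma t\ge\sqrt L$.

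This proves (\ref{last}), and the theorem holds for $U'$ with $\lambda=L^{-1/4}$. \EProof

\section{Proof of the Level Statistics Theorem}\label{stat}

We prove convergence for $e^{-i\theta}U^\flat e^{iW^*}$, uniformly under (\ref{class}), for another $W^*$ of the same kind. This suffices: $V-V^\flat\to0$ in $C^{20}$, and the indicator of the conditioning event can be approximated in $L^1$ by continuous functions of $V$. We start from Theorem \ref{initial} and descend.

\hd{Step 1. The third form of $\cS$.} By (\ref{hrec}), $h\prec\lambda^{-1/10}$ for $\lambda^{-10}\le M\le\lambda^{-20}$. At $M=\lambda^{-20}$ diagonalize the Gram matrix $(\Tr\tilde A_i\tilde A_j)$. Write $Y=Y'+Y''$, where $Y'$ corresponds to the eigenvalues above $\lambda$. Then $Y'$ is regular by (G2), and $\eta\|Y'\|_\rho^2\prec h^2/\lambda$. Descend to $M=\lambda^{-10}$. By (\ref{vec}) we now have $\eta\|Y'\|_\rho^2\prec\lambda$. By (\ref{op}), the third form of $\E\,Y''\otimes Y''$ is still $\prec\lambda$. So the third form of $\cS$ is $\prec\lambda$.

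\hd{Step 2. The noise approaches the GOE.} Make the current operator symmetric. Put $\Theta=\cS-\E\,\cG_1\otimes\cG_1$, so that $\Theta[X]=\cS[X]-\tau(X)-X^T/N$. Let $\lambda_1=N^{-c_1}$, with $c_1$ much smaller than $c$. At this point the three forms of $\Theta$ are $\prec\lambda$, and
\begin{equation}\label{theta}
\eta\|\rho\,\Theta[w]\rho\|\prec\lambda\ \text{ for all words},\qquad h_\Theta:=\eta\|\Theta\|_\rho\prec\lambda^9M+\lambda_1^{-1/10}\lambda .
\end{equation}
Continue the descent with $\lambda_1$ in place of $\lambda$, down to $M=\lambda_1^{-5}$. All these bounds persist. Indeed, they imply $h_\Theta/\sqrt M\prec\lambda_1^2\lambda$, so (\ref{op}) preserves the bound on the forms. The map $\eta\rho\,\Theta[\,\cdot\,]\rho$ has $\g\le h_\Theta/\sqrt M$, so (\ref{linear}) and Step 6 of Section \ref{desc} preserve the bound on words. Finally, (\ref{four}) preserves the bound on $h_\Theta$.

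Make the resulting operator $U_0$ symmetric again. The conjugating matrix is $1+O(N^{-2/5})$ and preserves $\cS$. It changes the GOE terms in (\ref{theta}) by $\prec N^{-2/5}$. So (\ref{theta}) holds for $U_0$ with the same $\Theta$.

\hd{Step 3. The last piece of noise.} Put $t=\eta\lambda_1^{-1/2}$, $B=\sqrt tY$ and $U=U_0e^{iB}$. Write $U_0=e^{iH_0}$ and $H=2\tan(H_0/2)$, a real symmetric matrix. The eigenphases $\vartheta$ of $U$ are the points at which
\[2\tan\tfrac{H_0-\vartheta}2+2\tan\tfrac B2\]
is singular. The eigenvalues of this matrix of size $O(N^{-2/5})$ vary continuously with $\vartheta$, also through poles of the tangent, with derivative $-1+O(N^{-4/5})$. Hence the eigenphases of size $O(1/N)$ agree with the eigenvalues of $H+B$ up to $o(1/N)$.

Interpolate by $B_u=\sqrt t(\sqrt{1-u}\,Y+\sqrt u\,\cG_1)$, and let $R(\zeta)=(H+B_u-\zeta)^{-1}$. Put $\eta_1=\eta/\lambda_1$, $R_0=(H-i\eta_1)^{-1}$ and $R_1=R(i\eta_1)$. Estimate (\ref{form}) also holds for $\cG_1$, so the Neumann series bounds $\rho^{-1}R_1\rho^{-1}$. We use $\|B_u\|_\rho\prec\sqrt{tN}$ and the identities
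\[R_1=R_0-R_0B_uR_1,\qquad R=R_1+(\zeta-i\eta_1)R_1^2+(\zeta-i\eta_1)^2R_1RR_1.\]
For $|\zeta|\le C/N$ and $\mathrm{Im}\,\zeta=M^{-3}/N$ they give
\[\|\rho^{-1}(R-R_0)\rho^{-1}\|_\HS\prec M^C,\qquad\|\rho^{-1}R^2\rho^{-1}\|_\HS+\|\rho^{-1}R\|_\HS^2\prec NM^C .\]

Let $O\in C_c^\infty(\mathbb R)$ be real. Since $\mathrm{Im}\,\tau R(i/N)\prec N\eta_1\le M^2$, the statistic $\Tr\,O(N(H+B_u))$ differs by $\prec1/M$ from
\[\Psi=\frac1\pi\int O(x)\,\mathrm{Im}\,\tau R\big((x+iM^{-3})/N\big)\,dx .\]
By Gaussian integration by parts, $\frac d{du}\E e^{i\Psi}$ is $t/2$ times the pairing of $-\Theta$ with the Hessian of $e^{i\Psi}$. This produces the terms $t\,\tau(R^2\Theta[R])$, and $tN^{-2}$ times $\Theta$ paired with two squared resolvents. Now $R_0^*$ is an affine function of $K(z)$ for $z=(2-\eta_1)/(2+\eta_1)$, and $\Theta[1]=-1/N$. So the first bound in (\ref{theta}) controls $\Theta[R_0]$, and $h_\Theta$ controls everything else. All terms are $\prec M^C\lambda$, which tends to zero if $c_1$ is small. Thus $H+\sqrt tY$ and $H+\sqrt t\,\cG_1$ have the same limiting point process at $0$.

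\hd{Step 4. Dyson Brownian motion.} We use the following case of \cite[Theorem 2.2]{LSY}. Suppose that $\|H\|\le N^C$, and that $\mathrm{Im}\,\tau(H-\zeta)^{-1}$ is bounded above and below for $|\mathrm{Re}\,\zeta|\le1$ and $g\le\mathrm{Im}\,\zeta\le10$. Suppose also that $g\ge N^{\sigma-1}$ and $N^\sigma g\le t\le N^{-1/2}$, with $\sigma>0$. Then the correlation functions of $H+\sqrt t\,\cG_1$ at $0$, rescaled by the density of the free convolution, converge to those of $\mathrm{Sine}_1$.

Because $\theta$ is uniform, $\|H\|\le N^2$ with probability $1-o(1)$. The bound $|\tau(K)|\prec\lambda_1$ holds for all phases. It gives $\tau(H-\zeta)^{-1}=-1/(\zeta+2i)+o(1)$ in the required region, with $g=C\eta$. So the theorem applies, and the density at $0$ is $1/2\pi+o(1)$. This proves Theorem \ref{goe}. \EProof

\end{document}
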